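\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,tikz,enumerate}
\usepackage[T1]{fontenc}
\usepackage[textwidth=440pt, textheight=650pt]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On homeomorphisms of the Brownian trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The continuum random tree and the Brownian map are random metric spaces, but each has an almost sure homeomorphism type. The same is true of the trace of Brownian motion in $\R^d$ for $d=1$ and $d\geq4$, where it is an arc. In this article we settle the two remaining dimensions. For $d=2$ and $d=3$, two independent Brownian traces are almost surely not homeomorphic, and do not even have homeomorphic non-empty open subsets. We further show that the trace is topologically rigid: almost surely, every homeomorphism between two of its open subsets is the identity.

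No regularity is assumed of the homeomorphisms, and they need not extend to the ambient space. The proof identifies a topological invariant of certain cut points, which is altered by zig-zag patterns of the path at arbitrarily small scales.
\end{abstract}

\maketitle

\section{Introduction}

Many canonical random spaces have a topology that is not random at all. The Brownian map is homeomorphic to the sphere \cite{LeGallPaulin}. The continuum random tree is homeomorphic to a fixed self-similar tree \cite{CroydonHambly,BonkTran}, and the carpet of a simple conformal loop ensemble is homeomorphic to the Sierpi\'nski carpet, see \cite{CaiLiMesikepp}. To see that these spaces are random one has to use a finer structure, such as their quasisymmetric geometry. Troscheit \cite{Troscheit} showed that neither the Brownian map nor the continuum random tree embeds quasisymmetrically into a doubling space. Very recently, Miller and Tian \cite{MillerTian} proved that the Brownian map is quasisymmetrically rigid, and that two independent copies are not quasisymmetrically equivalent.

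Perhaps the most classical random continuum is the trace $W[0,1]$ of a Brownian motion $W$ in $\R^d$. It is an arc for $d=1$, and also for $d\geq 4$ since there are no double points \cite{DEK}. In dimensions two and three the path meets itself in every time interval. Mandelbrot \cite{Mandelbrot} raised the possibility that the planar trace is a Sierpi\'nski carpet, and Burdzy \cite{Burdzy} ruled this out by proving that it has cut points. This leaves the question of whether the trace has \emph{any} almost sure homeomorphism type. We are not aware of an earlier answer in either dimension.

The closest result is due to Yearwood \cite{Yearwood}. He showed that, for $\kappa\in(4,8)$, almost surely no homeomorphism of the closed half-plane maps the range of an $\mathrm{SLE}_\kappa$ onto that of an independent copy. This concerns ambient homeomorphisms, and its proof uses the arrangement of the complementary components. A homeomorphism between two traces need not extend to the plane, and in $\R^3$ the complement of the trace is connected. For the Brownian trace itself, Cai, Li, and Mesikepp \cite{CaiLiMesikepp} studied obstructions to quasisymmetric uniformisation.

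We show that the topology of the trace is random for $d=2$ and $d=3$, even locally. Almost surely, no non-empty open subset of the trace is homeomorphic to an open subset of a given space, or of an independent trace. Moreover, the only homeomorphism of the trace onto itself is the identity. So the two properties that Miller and Tian established for quasisymmetric maps of the Brownian map hold for \emph{all} homeomorphisms of the Brownian trace.

Our starting point is the method of \cite{Troscheit}. There, one isolates a finite structure that the maps in question must preserve, produces it with positive probability by making a Brownian path follow a zig-zag, and finds it at infinitely many scales by scaling and the Borel--Cantelli lemma. We replace the approximate stars of \cite{Troscheit} by topological structures that we call \emph{ladders}. Their mere presence does not distinguish two traces, since both contain them. We therefore record the order in which they occur on the way to a special cut point. A space has only countably many such points, and so it suffices to show that the record has no atoms. A countability argument of this kind was also used in \cite{Yearwood}. The main difficulty is that the special points are exceptional, so that the scales around them are not independent. We deal with this by a reversible surgery on the path, in the spirit of Kesten's pattern theorem \cite{Kesten}. We combine it with the familiar principle that most annuli around every point are well behaved, see e.g.\ \cite{MillerQian}.

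The article is organised in the following way. In Section~\ref{sect:profiles} we define the \emph{profile} of a point, show that a space carries only countably many profiles (Theorem~\ref{thm:countable}), and describe the effect of a ladder. In Section~\ref{sect:cut} we prove that the profile of a Brownian cut point has no atoms (Theorem~\ref{thm:noatoms}). Section~\ref{sect:trace} contains our main results, Theorems~\ref{thm:random} and~\ref{thm:rigid}, and Section~\ref{sect:discussion} discusses some further questions. Proofs are collected at the end of each section.

\section{Barriers and profiles}\label{sect:profiles}

By a \textbf{Peano space} we mean a separable metric space that is connected, locally connected, and locally compact. The image of a path is a compact Peano space. A \textbf{continuum} is a non-empty compact connected set. We recall that the components of an open subset of a Peano space are open and arcwise connected, and that every compact subset of such a component lies in a continuum inside it, see \cite{Whyburn}. We write $B(x,r)$ for open balls and $\N=\{0,1,2,\dots\}$.

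\subsection{The profile of a point}
Let $K$ be a Peano space and let $x,y\in K$ be distinct. We think of travelling from $y$ towards $x$.

\begin{definition}
A \textbf{barrier} is a continuum $R\subset K\setminus\{x,y\}$ that meets every path from $y$ to $x$. We write $O(R)$ for the component of $K\setminus R$ containing $y$, and $R\prec R'$ if $R\subset O(R')$.

Two disjoint barriers $R,R'$ are \textbf{$k$-separated} if some set of at most $k$ points, disjoint from $R\cup R'$, meets every path from $R$ to $R'$. A \textbf{$k$-chain} is a finite family of pairwise disjoint, pairwise $k$-separated barriers.
\end{definition}

If $R$ and $R'$ are $k$-separated, then at most $k$ pairwise disjoint continua can meet both of them. The profile compares the number of bottlenecks of width three with the number of bottlenecks of width seven.

\begin{definition}
A \textbf{window} for $(K,x,y)$ is an open neighbourhood $Z$ of $x$ whose closure is compact, does not contain $y$, and contains no barrier consisting of a single point. Given a window and a barrier $R$, let $n_k(R)$ be the largest size of a $k$-chain all of whose members $D$ satisfy $D\subset Z$ and $D\prec R$. The \textbf{profile} is
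\[
\Gamma=\{(0,0)\}\cup\{(n_3(R),n_7(R)) : R\subset Z\text{ is a barrier}\}.
\]
\end{definition}

We will see that $n_k(R)$ is finite. The distance between two subsets of $\N^2$ is their Hausdorff distance in the maximum norm, and we call them \textbf{close} if it is finite. Recall that $x$ is a cut point of $K$ if $K\setminus\{x\}$ is disconnected.

\begin{theorem}\label{thm:countable}
For every separable metric space $X$ there is a countable family $\cF(X)$ of subsets of $\N^2$ with the following property. Let $x$ be a cut point of a compact Peano space $K$, and suppose that $(K,x,y)$ has a window with unbounded profile $\Gamma$. If some open neighbourhood of $x$ is homeomorphic to an open subset of $X$, then $\Gamma$ is close to a member of $\cF(X)$.
\end{theorem}

\subsection{Ladders}
We now describe the structure that we use to alter a profile, see Figure~\ref{fig:ladder}.

\begin{definition}
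Let $6\leq s<m$. Put $k_j=7$ for $j\leq s$ and $k_j=3$ for $j>s$. An \textbf{$(s,m)$-ladder} is a family of paths $\alpha_{i,j}$ in $\R^d$, where $1\leq j\leq m$ and $1\leq i\leq k_j$, such that
\begin{enumerate}
\item $\alpha_{i,j+1}$ starts where $\alpha_{i,j}$ ends, and they have no other common point,
\item $\alpha_{i,j}$ meets $\alpha_{i+1,j}$,
\item all other pairs are disjoint.
\end{enumerate}
Its \textbf{strands} are the sets $\bigcup_j\alpha_{i,j}$ and its \textbf{rungs} are the continua $L_j=\bigcup_i\alpha_{i,j}$. We write $\Lambda$ for both the ladder and its union.

The ladder \textbf{splits} a compact Peano space $K\subset\R^d$ if $x,y\notin\Lambda$ and $K=K^y\cup\Lambda\cup K^x$, where $K^y\ni y$ and $K^x\ni x$ are disjoint continua, $K^y$ meets $L_1$ and no other rung, and $K^x$ meets $L_m$ and no other rung.
\end{definition}

\begin{figure}[htb]
\begin{tikzpicture}[x=.95cm,y=.36cm]
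\foreach \j in {1,...,6} \fill[black!15] (\j-.2,.6) rectangle (\j+.2,7.4);
\foreach \j in {7,8,9} \fill[black!15] (\j-.2,.6) rectangle (\j+.2,3.4);
\draw[thick] (0,1)--(10,1) (0,2)--(10,2);
\draw[thick,rounded corners] (0,7)--(6,7)--(6,6)--(1,6)--(1,5)--(6,5)--(6,4)--(1,4)--(1,3)--(10,3);
\node at (-.6,4) {$K^y$};
\node at (10.6,2) {$K^x$};
\node at (1,-.4) {$L_1$};
\node at (6,-.4) {$L_s$};
\node at (9,-.4) {$L_m$};
\end{tikzpicture}
\caption{A ladder drawn by three paths, one of which is a zig-zag. Neighbouring strands meet in each shaded region.}
\label{fig:ladder}
\end{figure}

\begin{proposition}\label{prop:ladder}
Let $C\in\N$ and $m=6C+39$. To every $(6,m)$-ladder $\Lambda$ one can assign, in a Borel way, an integer $s(\Lambda)\geq 6$ with the following property. Let $K$ be split by $\Lambda$, and let $K'$ be split by an $(s,s+1)$-ladder $\Lambda'$ with $s\geq s(\Lambda)$. Suppose that $x$, $y$, $K^y$, and the first five rungs are the same in both. If $B_0$ is a ball containing both ladders such that $K\cap B_0$ and $K'\cap B_0$ are windows, then the two profiles are at distance greater than $2C$.
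\end{proposition}

\subsection{Proofs for Section \ref{sect:profiles}}

\begin{lemma}\label{lem:order}
The relation $\prec$ is a strict partial order, and two barriers are comparable if and only if they are disjoint. If $R\prec R'$, then $R'\cap O(R)=\varnothing$.
\end{lemma}

\begin{proof}
Comparable barriers are clearly disjoint. Let $R,R'$ be disjoint and take a path from $y$ to $x$. If its first point in $R\cup R'$ lies in $R$, then $R\prec R'$. If its last point in $R\cup R'$ lies in $R$, then $R\not\prec R'$, as otherwise $x\in O(R')$. So exactly one of $R\prec R'$ and $R'\prec R$ holds. In the first case the connected set $R'$ is disjoint from $O(R)$. Hence $O(R)\subset O(R')$, which gives transitivity.
\end{proof}

Let $\Omega$ be the component of $K\setminus\{x\}$ containing $y$. It is closed in $K\setminus\{x\}$ and contains every barrier.

\begin{lemma}\label{lem:finite}
Let $k\geq1$.
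\begin{enumerate}[(a)]
\item Let $H\subset K$ be compact and $\eta>0$. There is $M$ such that among any $M$ continua in $H$ of diameter at least $\eta$, two are joined by $k+1$ disjoint continua.
\item Let $Z$ be a window and $\eps>0$. Call a barrier \textbf{shallow} if it lies in $Z$ but not in $B(x,\eps)$. Then $k$-chains of shallow barriers have bounded size. Further, $n_k$ is finite on all barriers and bounded on the shallow ones.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $\eta'>0$ such that any two points of $H$ at distance less than $\eta'$ lie in a continuum of diameter less than $\eta/(2k)$. Among sufficiently many compact subsets of $H$ there are two, $R$ and $R'$, at Hausdorff distance less than $\eta'$. The continuum $R$ contains $k+1$ points at mutual distances at least $\eta/k$. We join each of them to $R'$ by a continuum of diameter less than $\eta/(2k)$.

(b) Suppose that there are shallow barriers with diameters tending to $0$. A subsequence converges to a point of $\overline Z\setminus\{x\}$ that lies on every path from $y$ to $x$, contrary to the definition of a window. So the diameters are bounded below, and (a) bounds the size of a chain. For any barrier $R$, the set $O(R)$ avoids a neighbourhood of $x$. Since $\eps$ was arbitrary, $n_k(R)$ is finite.

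Finally, take a continuum $H\subset\Omega$ containing $y$ and $(\Omega\cap\overline Z)\setminus B(x,\eps)$. Every shallow $R$ meets $H$. If a barrier $D$ avoids $H$, then $H\subset O(D)$, and so $D\not\prec R$ by Lemma~\ref{lem:order}. Thus every $D\prec R$ meets $H$. As $x\notin H$, the first claim with a smaller $\eps$ bounds $n_k(R)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $K$ be compact and suppose that $(K,x,y)$ has a window with unbounded profile $\Gamma$. Let $V$ be a connected open neighbourhood of $x$. Then $V\setminus\{x\}$ has a component $\Omega'$ such that, for every $y'\in\Omega'$, the triple $(V,x,y')$ has a window and all its profiles are close to $\Gamma$.
\end{lemma}

\begin{proof}
Choose a continuum $H\subset\Omega$ containing $y$ and $\Omega\setminus V$. By Lemma~\ref{lem:finite}, every neighbourhood of $x$ contains a barrier. Fix a barrier $R_0\subset V\setminus H$, so that $H\subset O(R_0)$. Let $\Omega'$ be the component of $V\setminus\{x\}$ containing $R_0$. Given $y'\in\Omega'$, choose a continuum $H'\subset\Omega'$ containing $R_0$ and $y'$, and a continuum $H''\subset\Omega$ containing $H\cup H'$. Take $\eps$ so small that $B(x,\eps)\subset V\setminus H''$. We compare the two triples on continua $D,D'\subset B(x,\eps)\setminus\{x\}$.

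The points $y$ and $y'$ lie in the same component of $K\setminus D$. So if $D$ is a barrier in $K$, it is one in $V$. If it is not a barrier in $K$, take an arc from $y$ to $x$ avoiding $D$. After its last visit to $R_0$ this arc avoids $O(R_0)\supset H$, and hence stays in $V$. Together with $H'$ it connects $y'$ to $x$ in $V\setminus D$. Thus the two notions of barrier agree.

If $D\prec D'$ in $V$ then $D\prec D'$ in $K$, and Lemma~\ref{lem:order} gives the converse. In this case every path from $D$ to $D'$ contains a subpath from $D$ to $D'$ whose interior avoids both. This subpath lies in $\Omega\setminus O(D)\subset V$. So the two notions of $k$-separation agree as well.

In particular, small balls around $x$ are windows for $(V,x,y')$. Given any window for this triple, decrease $\eps$ so that $B(x,\eps)$ lies in both windows. By Lemma~\ref{lem:finite}(b), the two functions $n_k$ differ by a bounded amount on barriers in $B(x,\eps)$, and each is bounded on the remaining barriers in its window. Hence the profiles are close.
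\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:countable}]
We may replace $X$ by the union of its open subsets that are locally compact and locally connected. Then $X$ has a countable base consisting of Peano spaces. Fix such a base and a countable dense set $Y\subset X$.

Let $V$ be in the base and $a,y'\in Y\cap V$. Consider the points $x'\in V\setminus\{a,y'\}$ that separate $a$ from $y'$ in $V$ and for which $(V,x',y')$ has a window. We claim that there are countably many. Two such points are disjoint barriers for $(V,a,y')$. By Lemma~\ref{lem:order} one of them separates the other from $y'$, and so lies in none of the other's windows. Therefore those $x'$ which have a window containing $V\cap B(x',1/n)$ are at mutual distances at least $1/n$. The claim follows by separability. For each of the countably many triples $(V,x',y')$ obtained in this way, choose one window and put its profile in $\cF(X)$.

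Now let $h$ be a homeomorphism from an open neighbourhood of $x$ onto an open subset of $X$. Choose $V$ in the base, containing $h(x)$ and contained in the image of $h$. Let $\Omega'$ be given by Lemma~\ref{lem:local} for $h^{-1}(V)$. Since $x$ is a cut point of $K$, the set $V\setminus\{h(x)\}$ has a component other than $h(\Omega')$. Choose $a\in Y$ in such a component and $y'\in Y\cap h(\Omega')$. Windows and profiles are preserved by homeomorphisms. So $(V,h(x),y')$ is one of our triples, and its profile is close to $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:compare}
If $n_3(R)\geq n_3(R')+2$, then $n_7(R')\leq n_7(R)+3$.
\end{lemma}

\begin{proof}
A $3$-chain realising $n_3(R)$ has two members $D_1,D_2$ that do not precede $R'$. Suppose that $D\prec R'$ but $D\not\prec R$. By transitivity $D$ is comparable with neither $D_1$ nor $D_2$, and so it meets both. At most three disjoint barriers can do this. Hence all but three members of a $7$-chain realising $n_7(R')$ precede $R$.
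\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ladder}]
We begin with three remarks on a space split by an $(s,m)$-ladder. First, the rungs are barriers, $L_i\prec L_j$ for $j\geq i+2$, and the set $L_j\cap L_{j+1}$ consists of at most $k_{j+1}$ points. It separates $K^y\cup\bigcup_{i<j}L_i$ from $\bigcup_{i>j+1}L_i$.

Second, put $K_5=K^y\cup L_1\cup\dots\cup L_5$. Then $O(L_5)$ is the component of $y$ in $K_5\setminus L_5$. A continuum in $O(L_5)\setminus\{y\}$ is a barrier if and only if it separates $y$ from $L_5$ in $K_5$. Whether two such barriers $D\prec D'$ are $k$-separated depends only on paths in $O(D')\cup D'\subset K_5$. So the numbers $N_k=n_k(L_5)$ are the same in $K$ and $K'$.

Third, a barrier $D$ with $D\not\prec L_5$ and $L_2\not\prec D$ meets both $L_2$ and $L_5$, and these rungs are $7$-separated. Hence
\begin{equation}\label{eq:split}
n_k(L_j)\leq N_k+7+\max\{\#\mathcal D : \mathcal D\text{ is a $k$-chain with }L_2\prec D\prec L_j\text{ for all }D\in\mathcal D\}.
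\end{equation}
A barrier with $L_2\prec D\prec L_j$ lies in the ladder, and meets every strand that runs from $L_2$ to $L_j$.

Now consider $K$. A barrier between $L_2$ and $L_m$ meets the first and third strands, which are a positive distance apart. By Lemma~\ref{lem:finite}(a), applied in the Peano space $\Lambda$, a $7$-chain of such barriers has at most $M(\Lambda)$ members. The proof of that lemma gives a bound that depends only on $\Lambda$ and is Borel. Further, we can extend a $3$-chain realising $N_3$ by the rungs $L_8,L_{11},\dots$ of index at most $m-2$. Thus
\begin{equation}\label{eq:short}
n_3(L_m)\geq N_3+m/3-3=N_3+2C+10\quad\text{and}\quad n_7(L_m)\leq N_7+7+M(\Lambda).
\end{equation}

Next consider $K'$, where we use primes. No two barriers between $L'_2$ and $L'_s$ are $3$-separated. Indeed, the three separating points would have to meet all seven strands, and no point lies on more than two. Using \eqref{eq:split}, and extending a $7$-chain as before, we get
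\begin{equation}\label{eq:long}
n'_3(L'_s)\leq N_3+8\quad\text{and}\quad n'_7(L'_s)\geq N_7+s/3-3.
\end{equation}

Suppose that the profiles are within distance $2C$. By \eqref{eq:short} there is a barrier $R$ in $K'$ with $n_3'(R)\geq N_3+10$ and $n_7'(R)\leq N_7+7+M(\Lambda)+2C$. Lemma~\ref{lem:compare} and \eqref{eq:long} then give $s/3\leq M(\Lambda)+2C+13$. So we may take $s(\Lambda)=3M(\Lambda)+6C+40$.
\end{proof}

\section{Result for Brownian cut points}\label{sect:cut}

From now on $d\in\{2,3\}$.

\subsection{Cut points of Brownian motion}
We use the following almost sure properties of a Brownian motion $W$ in $\R^d$.
\begin{enumerate}[(B1)]
\item There are arbitrarily small $t>0$ with $W[0,t)\cap W[t,1]=\varnothing$. This is due to Burdzy \cite{Burdzy}, see also \cite{Lawler}. The case $d=3$ follows from $d=2$ by projection.
\item No cut point of $W[0,1]$ is visited twice during $[0,1]$. This is due to Burdzy and Lawler \cite{BurdzyLawler}.
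\item For all $s<t$, the set $W[s,t]$ has Hausdorff dimension $2$ and zero two-dimensional Hausdorff measure, see \cite[Chapter 4]{MortersPeres}. In particular it is not polar, and for $d=3$ its removal disconnects no connected open subset of $\R^3$.
\end{enumerate}
By scaling, (B1) and (B2) hold on all intervals $[0,q]$ with $q$ rational.

Let $\Prob$ be the law of a Brownian path $\omega$ started at $0$ and stopped at its exit time $\tau$ from $B(0,2)$. Write $K=\omega[0,\tau]$ and $y=\omega(\tau)$. Property (B2) passes to $K$, since a cut point of $K$ that is visited twice is also one for $\omega[0,q]$ when $q<\tau$ is near $\tau$. Call $t$ a \textbf{cut time} if $\omega[0,t)\cap\omega[t,\tau]=\varnothing$. An increasing limit of cut times is a cut time. So, writing $\tau_1$ for the exit time from $B(0,1)$, there is a last cut time $g\leq\tau_1$. We set
\[
x=x(\omega)=\omega(g)\quad\text{and}\quad\cG=\{0<g<\tau_1\}=\{0<|x|<1\}.
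\]
By (B1) we have $g>0$ almost surely. By (B3), the path returns to $\omega[0,\tau_1)$ after time $\tau_1$ with positive probability. Hence $\Prob(\cG)>0$. On $\cG$ the point $x$ is a cut point of $K$, and so it is almost surely visited only once.

\subsection{The profile has no atoms}
Call an open ball \textbf{rational} if it has rational centre and radius, and its closure lies in $B(0,1)\setminus\{0\}$.

\begin{theorem}\label{thm:noatoms}
Let $\Gamma_0\subset\N^2$. Almost surely on $\cG$, there is a rational ball $B_0$ such that $K\cap B_0$ is a window for $(K,x,y)$, and no such window has a profile close to $\Gamma_0$.
\end{theorem}

Taking $\Gamma_0=\{(0,0)\}$ shows that the profile is unbounded. Letting $\Gamma_0$ range over $\cF(X)$, we obtain the following from Theorem~\ref{thm:countable}.

\begin{corollary}\label{cor:germ}
Let $X$ be a separable metric space. Almost surely on $\cG$, no open neighbourhood of $x$ in $K$ is homeomorphic to an open subset of $X$.
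\end{corollary}

\subsection{Proofs for Section \ref{sect:cut}}
We work with paths $\gamma\colon[0,|\gamma|]\to\R^d$ of finite duration. The distance between two paths is the difference of their durations plus their uniform distance, each path being kept constant after its end. We use the Brownian path measures
\[
\mu_{a,b}=\int_0^\infty p_t(a,b)\,\Prob^t_{a,b}\,dt,
\]
where $p_t$ is the heat kernel and $\Prob^t_{a,b}$ is the law of the Brownian bridge from $a$ to $b$ of duration $t$, cf.\ \cite{LawlerWerner}. Time reversal maps $\mu_{a,b}$ to $\mu_{b,a}$, and Brownian scaling by $r$ maps it to $r^{d-2}\mu_{ra,rb}$. By the Markov property, concatenation maps
\begin{equation}\label{eq:concat}
\int\mu_{a,c_1}\otimes\mu_{c_1,c_2}\otimes\dots\otimes\mu_{c_n,b}\,dc_1\cdots dc_n\quad\text{to}\quad\frac{|\gamma|^n}{n!}\,\mu_{a,b}(d\gamma).
\end{equation}
So sets of paths of positive measure can be built one segment at a time.

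\begin{lemma}\label{lem:support}
\begin{enumerate}[(a)]
\item Let $U\subset\R^d$ be open and connected, and let $a,b\in U$. The paths that stay in $U$ have positive $\mu_{a,b}$-measure. So do those that also hit a given non-polar compact subset of $U$.
\item Consider an open box $(h-\eps,h+\eps)\times V$ in some affine coordinates, and let $u$ be the first coordinate. Call a path in this box a \textbf{cut segment} if it starts in $\{u<h-\eps/2\}$, ends in $\{u>h+\eps/2\}$, and is the concatenation of a first half in $\{u<h+\eps/2\}$ and a second half in $\{u>h-\eps/2\}$ that have only one point in common. Cut segments have positive measure for $\iint\mu_{a,b}\,da\,db$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is the positivity of the Green function of $U$. A non-polar compact subset of $U$ is hit before leaving $U$ with positive probability, and the second claim follows from the strong Markov property.

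(b) Take $t$ as in (B1) and a small ball centred at $W(t)$. Let $\sigma$ be the last time before $t$, and $\sigma'$ the first time after $t$, at which $W$ is on its boundary. Choose rationals with $\sigma<q<t<q'<\sigma'$. The halves $W[q,t]$ and $W[t,q']$ have one common point. By (B2), their free ends are joined to the boundary by the disjoint paths $W[\sigma,q]$ and $W[q',\sigma']$, each of which avoids the opposite half.

There are countably many pairs $(q,q')$. So, by translation invariance, the paths that admit such halves and such connections in a ball inside $(h-\eps/2,h+\eps/2)\times V$ have positive measure. For each of them, continue the two connections disjointly outside the ball to the two ends of the box. Now use (a) to extend the path in thin neighbourhoods of these connections.
\end{proof}

Fix $\Gamma_0$, a rational ball $B_0$, and $C\in\N$. Let $E$ be the event that $x\in B_0$, that $K\cap B_0$ is a window, and that its profile is within distance $C$ of $\Gamma_0$. We remove a Borel null set from $E$, so that (B2) and (B3) hold on it. Our aim is to show that $\Prob(E)=0$.

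The event $E$ is Borel. To see this, consider the countable family of continua that are finite unions of sets $\omega[q,q']$ with $q,q'$ rational. Every continuum in $K$ is contained in arbitrarily near members of this family. A sufficiently small enlargement of finitely many barriers preserves their order, their $k$-separation, and their numbers $n_k$. So all quantifiers over barriers and paths may be restricted to this family. It remains to express that some $k$ points, outside a given compact set, meet every member of a countable family of continua. By compactness this is also a countable condition.

\subsubsection*{Surgery}
For $z\in\R^d$ and $r>0$ with $B(z,5r)\subset B(0,2)\setminus\{0\}$, put
\[
A=\{w: r<|w-z|<3r\}\quad\text{and}\quad A^+=\{w: r/2<|w-z|<4r\}.
\]
A \textbf{surgery} on $\omega$ is performed as follows. Choose times $p_1<q_1<\dots<p_l<q_l$ with $\omega[p_i,q_i]\subset A$, and delete these $l$ subpaths. This leaves pieces $\eta_0,\dots,\eta_l$. Permute $\eta_1,\dots,\eta_{l-1}$, and join consecutive pieces by $l$ new paths in $A$. The result is a path $\omega'$.

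We measure surgeries by summing over $l$ and the permutation, using $r^{-4}dp_i\,dq_i$ for each pair of times, and using $r^{d-2}\mu_{a,b}$ for each new path from $a$ to $b$. These weights are scale invariant. For $\delta>0$ we keep only the surgeries in which $l\leq1/\delta$, all deleted and all new paths have duration at least $\delta r^2$, and both $\omega$ and $\omega'$ spend time at most $r^2/\delta$ in $A$. This defines a kernel $\cS^\delta_{z,r}(\omega,d\omega')$, which increases as $\delta$ decreases.

\begin{lemma}\label{lem:symmetric}
The total mass of $\cS^\delta_{z,r}(\omega,\cdot)$ is bounded by a constant depending only on $\delta$. The measure $\Prob(d\omega)\cS^\delta_{z,r}(\omega,d\omega')$ is symmetric in $\omega$ and $\omega'$.
\end{lemma}

\begin{proof}
The times contribute at most $\delta^{-2l}$, and each new path at most $\int_\delta^{1/\delta}(2\pi t)^{-d/2}dt$. This gives the bound. By the Markov property, cutting at the chosen times maps $\Prob(d\omega)\,dp\,dq$ to
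\[
\mu_{0,a_1}(d\eta_0)\prod_{i=1}^{l-1}\mu_{b_i,a_{i+1}}(d\eta_i)\;\Prob_{b_l}(d\eta_l)\prod_{i=1}^l\mu_{a_i,b_i}(d\beta_i)\,da_i\,db_i.
\]
Here the $\beta_i$ are the deleted paths, each $\mu$ is restricted to paths in $B(0,2)$, and $\Prob_b$ is the law of the stopped motion started at $b$. Thus $\eta_1,\dots,\eta_{l-1}$ are sampled from a product of identical measures. Given all the pieces, the deleted paths and the new paths are sampled by the same rule, applied to two orders. Relabelling the pieces by the permutation therefore exchanges $\omega$ and $\omega'$. Our restrictions are symmetric as well.
\end{proof}

A \textbf{visit} to $A$ starts when $\omega$ hits $\overline A$ and ends when it next leaves $A^+$. The \textbf{local datum} of $\omega$ at $(z,r)$ is the finite ordered list $\xi$ of its successive visits, translated and rescaled so that $(z,r)$ becomes $(0,1)$. We say that $(z,r)$ \textbf{fits} $\omega$ if $x(\omega)\in B(z,r/4)$ and $B(z,5r)\subset B_0$. The next lemma is the heart of the proof. It says that we can always leave $E$, at a cost that depends only on the local datum.

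\begin{lemma}\label{lem:surgery}
For every $\xi$ there is $\delta>0$ such that the following holds. If $\omega\in E$, if $(z,r)$ fits $\omega$, and if the local datum of $\omega$ at $(z,r)$ is $\xi$, then
\begin{equation}\label{eq:leave}
\cS^\delta_{z,r}\big(\omega,\{\omega'\notin E : x(\omega')=x(\omega)\}\big)\geq\delta.
\end{equation}
\end{lemma}

\begin{proof}
Write $P=\omega[0,g]$ and $F=\omega[g,\tau]$, so that $P\cap F=\{x\}$. Both sets meet the sphere $\Sigma=\partial B(z,2r)$.

\emph{Step 1: a separating set.} We find a compact set $J$, whose complement has two components containing $x$ and $y$ respectively. We call these the $x$-side and the $y$-side. We also find an open set $U\subset A\setminus P$ such that
\[
F\cap J\subset U,\qquad U\cap J=U\cap\Sigma,
\]
and such that the parts $U^x$ and $U^y$ of $U$ on the two sides are connected.

For $d=3$ we take $J=\Sigma$ and $U=A\setminus P$, and use (B3). For $d=2$, choose $g'<g$ such that $P'=\omega[0,g']$ contains $P\cap\Sigma$. As $F$ avoids $P'$, there is a polygonal path from $x$ to $y$ that avoids $P'$ and is transversal to $\Sigma$. It crosses $\Sigma$, and hence some component $I$ of $\Sigma\setminus P$, an odd number of times. Join the endpoints of $I$ by a possibly degenerate arc in $P'$. This gives a Jordan curve $J$, which separates $x$ from $y$ by parity. The set $F\cap J=F\cap I$ is compact and non-empty, and we let $U$ be a thin annular sector around a subarc of $I$ containing it.

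\emph{Step 2: cutting and reordering.} Choose $g<p_1<q_1<\dots<p_l<q_l$ such that $\omega[p_i,q_i]\subset U$, and such that the intervals $(p_i,q_i)$ cover all times after $g$ at which $\omega$ is in $J$. Then $\omega[g,p_1]$ lies on the $x$-side, $\eta_l$ lies on the $y$-side, and each of $\eta_1,\dots,\eta_{l-1}$ lies on one side. We reorder these so that the pieces on the $x$-side come first.

Let $t_-\leq p_1$ and $t_+\geq q_l$ be the first and last times at which $\omega$ is in $\Delta=\bigcup_i\omega[p_i,q_i]$. For small $\theta>0$ we have
\[
H^x=\omega[t_--\theta,t_-]\subset U^x\quad\text{and}\quad H^y=\omega[t_+,t_++\theta]\subset U^y,
\]
and these sets are not polar. We keep $t_\pm$, $H^x$, $H^y$ fixed and let the endpoints of each $[p_i,q_i]$ move slightly inwards. The times then range over a set of positive measure.

Take a small closed cube $Q\subset U$ that is centred on $\Sigma$, has one axis normal to $\Sigma$, and avoids all the pieces $\eta_i$. If it is small enough, $U^x\setminus Q$ and $U^y\setminus Q$ are connected. We join consecutive pieces on the same side by paths in these two sets. There remains one new path, which has to pass from the $x$-side to the $y$-side.

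\emph{Step 3: drawing a ladder.} Use affine coordinates $(u,v,w)$ in which
\[
Q=[0,1]\times[0,8]\times[-1,1]^{d-2}
\]
and $u$ increases from the $y$-side to the $x$-side. As $Q$ is small, the parts $|u|\leq1/4$ and $|u-1|\leq1/4$ of the cylinder $\R\times[0,8]\times[-1,1]^{d-2}$ lie in $U^y$ and $U^x$ respectively. For $1\leq i\leq7$, the \emph{narrow lane} $i$ and the \emph{wide lane} $i$ are the parts of the open cylinder where $|v-i|<1/10$ and $|v-i|<9/10$. A wide lane meets only its neighbouring wide lanes, and no narrow lane but its own.

Given $6\leq s<m$, choose disjoint intervals $(h_j-\eps_j,h_j+\eps_j)$, $0\leq j\leq m$, in increasing order, with $\eps_j\leq1/4$, $h_0=\eps_0/2$, and $h_m=1-\eps_m/2$. Over the $j$th interval place a cut segment in each of the following narrow lanes: lanes $1,2,7$ if $j=0$, all seven lanes if $0<j<s$, and lanes $1,2,3$ if $j\geq s$.

For $1\leq j\leq m$ and $i\leq k_j$, join the cut segments $j-1$ and $j$ of lane $i$ by a \emph{link}. This is a path in the part of the wide lane $i$ where
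\[
h_{j-1}+\eps_{j-1}/2<u<h_j-\eps_j/2.
\]
Where a cut segment is missing, we let two neighbouring links share an endpoint. We do this for the lanes $(3,4)$ and $(5,6)$ at the start of the links with $j=1$, and for the lanes $(4,5)$ and $(6,7)$ at the end of the links with $j=s$. We require that links with the same $j$ in neighbouring lanes meet. This has positive measure by Lemma~\ref{lem:support}(a) and (B3): choose them in order of $i$, letting each one hit the previous link and enter the next wide lane.

Let $\alpha_{i,j}$ consist of a link and the adjoining halves of cut segments. By construction these paths form an $(s,m)$-ladder $\Lambda\subset Q$. The cut segments and links together form the three paths of Figure~\ref{fig:ladder}. The last new path of our surgery runs as follows:
\begin{itemize}
\item through $U^x\setminus Q$ to lane $1$, and along this lane to the $y$-side;
\item through $U^y\setminus Q$ to lane $7$, hitting $H^y$ on the way;
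\item along the zig-zag in lanes $7,6,5,4,3$ to the $x$-side;
\item through $U^x\setminus Q$ to lane $2$, hitting $H^x$ on the way;
\item along this lane to the $y$-side, and through $U^y\setminus Q$ to the next piece.
\end{itemize}
By Lemma~\ref{lem:support} all these choices have positive measure.

The ladder splits the trace of the resulting path $\omega'$. Indeed, the remainder of $\omega'$ consists of $P$, of subpaths on the $x$-side, and of subpaths on the $y$-side that avoid $P$. The first two kinds form $K^x$ and the third forms $K^y$. These sets are connected because $H^x$ and $H^y$ are hit.

\emph{Step 4: the cut point is unchanged.} The new paths avoid $P$, so $g$ is a cut time of $\omega'$. Let $t>g$ satisfy $\omega'[0,t)\subset B(0,1)$. We show that $t$ is not a cut time of $\omega'$. Let $t'_+$ be the time of $\omega'$ corresponding to $t_+$.

If $t\leq t_-$, then $g<t\leq\tau_1$, and so $\omega(a)=\omega(b)$ for some $a<t\leq b$. This point is not in $\Delta$, so both visits to it survive the surgery. If $t>t'_+$, the corresponding time of $\omega$ is again at most $\tau_1$, because $A\subset B(0,1)$. The same argument applies, since $\omega$ avoids $\Delta$ after $t_+$. Finally, let $t_-<t\leq t_+'$, and let $t^y<t^x$ be the times at which the last new path hits $H^y$ and $H^x$. If $t\leq t^x$, then $\omega'(t^x)\in H^x\subset\omega'[0,t)$. If $t>t^x$, then $\omega'(t^y)$ lies in $H^y$, which is traced from time $t'_+\geq t$ onwards. In no case is $t$ a cut time. Hence $x(\omega')=x(\omega)$.

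\emph{Step 5: leaving $E$.} Use the same intervals for $j=0,\dots,5$, and the same last interval, for all $(s,m)$. Fix all the choices above except the links and cut segments that lie strictly between the cut segments with $j=5$ and the last ones. This fixes $K^y$ and the first five rungs. What remains to be chosen is five paths with given endpoints: one in each of the lanes $1,2,3$, one in the lanes $(4,5)$, and one in the lanes $(6,7)$.

Let $m=6C+39$. The choices that give a $(6,m)$-ladder $\Lambda$ have positive measure. So, for some $s$, the set $\mathcal A$ of those with $s(\Lambda)\leq s$ has positive measure. So does the set $\mathcal B$ of choices that give an $(s,s+1)$-ladder. The profiles of two paths in $E$ are within distance $2C$. By Proposition~\ref{prop:ladder}, either every choice in $\mathcal A$ or every choice in $\mathcal B$ gives $\omega'\notin E$.

Which alternative holds may depend on all of $\omega$. However, after rescaling, the sets of choices that we have described depend only on $\xi$ and on finitely many options. These are the number of visits before time $g$ and, for $d=2$, the arc $I$ and which half of $U$ is $U^x$. There are finitely many candidates for $I$, because $F\cap\Sigma$ is a compact subset of $\Sigma\setminus P$. Note also that the side of a piece $\eta_i$ can be read from its starting point in $U^x\cup U^y$.

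Fix the options. Integrate the smaller of the measures of $\mathcal A$ and $\mathcal B$ over the choices fixed at the start of this step. The result is positive, and it stays positive if we restrict all durations to a sufficiently large compact subinterval of $(0,\infty)$. By \eqref{eq:concat}, this gives a positive lower bound for the left-hand side of \eqref{eq:leave}. The bound is valid for all small $\delta$ and depends only on $\xi$ and the options. The lemma follows on taking $\delta$ small enough.
\end{proof}

Call $\xi$ \textbf{$\delta$-bad} if the conclusion of Lemma~\ref{lem:surgery} fails for this $\delta$. The $\delta$-bad data form an analytic, and so universally measurable, set. By the lemma these sets decrease to the empty set as $\delta\downarrow0$.

Put $r_j=10^{-j}$ and $\mathcal Z_j=(r_j/100)\Z^d$. Call $j$ a \textbf{good scale} for $\omega$ if there is $z\in\mathcal Z_j$ such that $(z,r_j)$ fits $\omega$ and the local datum at $(z,r_j)$ is not $\delta$-bad.

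\begin{lemma}\label{lem:good}
There is $\delta>0$ such that, almost surely on $E$, for all large $n$ at least half of the scales $j\in(n,2n]$ are good.
\end{lemma}

\begin{proof}
Fix $z\in\mathcal Z_{2n}$ with $r_n\leq|z|\leq1$. For $n<j\leq2n$ let $z_j$ be a point of $\mathcal Z_j$ nearest to $z$, and let $A_j\subset A_j^+$ be the annuli of $(z_j,r_j)$. The $A_j^+$ surround one another and have disjoint closures. Let $N$ be the total number of visits to the annuli $A_j$. We claim that, for an absolute constant $c>0$ and all $k$,
\begin{equation}\label{eq:visits}
\Prob(N\geq k\text{ and }|x-z|<r_{2n}/100)\leq(1-c)^k.
\end{equation}

For $d=2$, each visit has conditional probability at least $c$ of making a loop that separates the two boundary circles of its annulus $A_j^+$. If $|x-z|<r_{2n}/100$, such a loop lies in one of $\omega[0,g)$ and $\omega[g,\tau]$ and meets the other, which is impossible.

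For $d=3$, use the superharmonic function $f(w)=|w-z|^{-1/2}$, whose Laplacian is $-\frac14|w-z|^{-5/2}$. A visit to $A_j$ has expected duration comparable to $r_j^2$. So the conditional expectation of $f$ at its end is at most $1-c$ times the value at its start. Since $f\geq f(0)$ on all the annuli, optional stopping gives $\Prob(N\geq k)\leq(1-c)^k$. This proves \eqref{eq:visits}. Choose an integer $a$ with $(1-c)^a\leq10^{-7}$.

Now consider the event that $N\leq an$. List the indices $j$ of the successive visits. Consecutive indices differ by at most one, so there are at most $3^{an+1}$ lists. Let $\mathbb Q$ be the law of a rescaled visit started from normalised surface measure on $\partial A$. The origin and the endpoints of all visits lie outside every $A_j^+$. From such a point, the hitting distribution of $\overline{A_j}$ has density at most an absolute constant $c_1\geq1$ with respect to normalised surface measure. By the strong Markov property, on the event that the list is a given one of length $N$, the joint law of the rescaled visits is at most $c_1^N\mathbb Q^{\otimes N}$.

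At most $n/4$ indices occur more than $4a$ times in the list. So if more than $n/2$ of the local data at the $(z_j,r_j)$ are $\delta$-bad, then at least $n/4$ of them are $\delta$-bad and have at most $4a$ visits. Under the product measure these data are independent. The probability that this happens and that $N\leq an$ is therefore at most
\[
3^{an+1}\,c_1^{an}\,2^n\,\rho(\delta)^{n/4},\quad\text{where}\quad\rho(\delta)=\max_{k\leq4a}\mathbb Q^{\otimes k}(\delta\text{-bad}).
\]
As $\rho(\delta)\to0$, we can fix $\delta$ so that this is at most $3\cdot10^{-7n}$.

There are $O(10^{6n})$ choices of $z$. By the Borel--Cantelli lemma, almost surely for all large $n$, every such $z$ with $|x-z|<r_{2n}/100$ has at most $n/2$ bad data. On $E$, and for large $n$, a point of $\mathcal Z_{2n}$ nearest to $x$ is such a $z$, and all the pairs $(z_j,r_j)$ fit $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noatoms}]
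We first check that windows exist on $\cG$. A one-point barrier is a cut point of $K$. By (B2) it equals $\omega(t)$ for a unique $t$, and $t>g$. The connected sets $\omega[0,t)\ni x$ and $\omega(t,\tau]\ni y$ are then disjoint. So $t$ is a cut time, and $t>\tau_1$. Thus all one-point barriers lie in the compact set $\omega[\tau_1,\tau]$, which does not contain $x$. Any sufficiently small rational ball containing $x$ gives a window.

There are countably many choices of $B_0$ and $C$, so it remains to show that $\Prob(E)=0$. Take $\delta$ from Lemma~\ref{lem:good} and define
\[
\nu_j(d\omega,d\omega')=\sum_{z}\mathbf 1\{x(\omega)=x(\omega')\in B(z,r_j/4)\}\,\Prob(d\omega)\,\cS^\delta_{z,r_j}(\omega,d\omega'),
\]
where the sum is over $z\in\mathcal Z_j$ with $B(z,5r_j)\subset B_0$. Only boundedly many $z$ contribute for each $\omega$. By Lemma~\ref{lem:symmetric}, $\nu_j$ is symmetric and both its marginals are at most $c_2\Prob$, with $c_2$ independent of $j$. For any bounded continuous function $\phi$ on paths we therefore have
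\[
\nu_j(E\times E^c)\leq2c_2\lVert\mathbf 1_E-\phi\rVert_{L^1(\Prob)}+\int\mathbf 1_E(\omega)\,|\phi(\omega)-\phi(\omega')|\,d\nu_j.
\]
Fix $\omega\in E$. Since $x$ is visited only once, the first and last times at which $\omega$ is within distance $4r_j$ of $x$ both tend to $g$. A surgery only rearranges the path between these times, replacing subpaths of total duration at most $r_j^2/\delta$ inside $B(x,4r_j)$. So $\omega'\to\omega$ as $j\to\infty$, uniformly over the surgeries. The integral tends to $0$ by dominated convergence. Bounded continuous functions are dense in $L^1(\Prob)$, and hence
\[
\nu_j(E\times E^c)\to0.
\]
On the other hand, $\nu_j(E\times E^c)\geq\delta\,\Prob(E\cap\{j\text{ is good}\})$ by the definition of a good scale. Lemma~\ref{lem:good} and Fatou's lemma give
\[
\liminf_{n\to\infty}\frac1n\sum_{j=n+1}^{2n}\nu_j(E\times E^c)\geq\frac\delta2\,\Prob(E).
\]
Therefore $\Prob(E)=0$.
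\end{proof}

\section{The Brownian trace}\label{sect:trace}

We return to the trace $T=W[0,1]$ of a Brownian motion in $\R^d$, where $d\in\{2,3\}$. Open subsets of $T$ are meant in the relative topology.

\subsection{The topology of the trace is random}
Cut points of the kind studied in Section~\ref{sect:cut} occur in every time interval. This gives our first main result.

\begin{theorem}\label{thm:random}
Let $X$ be a separable metric space. Almost surely, no non-empty open subset of $T$ is homeomorphic to an open subset of $X$.
\end{theorem}

In particular, every homeomorphism type has probability zero. Conditioning on an independent copy, we obtain

\begin{corollary}\label{cor:independent}
Almost surely, two independent Brownian traces in $\R^2$, or in $\R^3$, have no homeomorphic non-empty open subsets. In particular, they are not homeomorphic.
\end{corollary}

Thus the Brownian trace in $\R^d$ has an almost sure homeomorphism type if and only if $d\notin\{2,3\}$.

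\subsection{The trace is rigid}
We can also compare one part of the trace with the rest of it.

\begin{theorem}\label{thm:rigid}
Almost surely, every homeomorphism $h\colon U\to V$ between open subsets of $T$ satisfies $h(w)=w$ for all $w\in U$. In particular, the identity is the only homeomorphism of $T$ onto itself.
\end{theorem}

It follows that a homeomorphism of $\R^d$ that maps $T$ onto itself fixes $T$ pointwise. Quasisymmetric maps are homeomorphisms, so the trace is also quasisymmetrically rigid and is not quasisymmetrically equivalent to an independent copy.

\subsection{Proofs for Section \ref{sect:trace}}
For rational $q\in(0,1)$ and an integer $k\geq1$, let $\omega_{q,k}$ be the path
\[
t\mapsto k\big(W(q+t/k^2)-W(q)\big),
\]
stopped on leaving $B(0,2)$. It has law $\Prob$. Let $[q,\tau_{q,k}]$ be the corresponding time interval of $W$, and let $x_{q,k}=W(q)+x(\omega_{q,k})/k$.

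\begin{lemma}\label{lem:dense}
Almost surely, for every rational $q\in(0,1)$ there are infinitely many $k$ such that $\omega_{q,k}\in\cG$ and $W[q,\tau_{q,k}]$ is a neighbourhood of $x_{q,k}$ in $T$.
\end{lemma}

\begin{proof}
We have $\tau_{q,k}\to q$. The event that $\omega_{q,k}\in\cG$ infinitely often has probability at least $\Prob(\cG)>0$, and so it has probability one by Blumenthal's zero-one law. If $\omega_{q,k}\in\cG$, then $x_{q,k}$ differs from $W(q)$ and $W(\tau_{q,k})$. The increments of $W$ before $q$ and after $\tau_{q,k}$ are independent of $\omega_{q,k}$, and points are polar. So, almost surely, $x_{q,k}$ is not in the compact set $W[0,q]\cup W[\tau_{q,k},1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
A non-empty open subset $U$ of $T$ contains $W(q)$ for some rational $q\in(0,1)$. Hence it contains $W[q,\tau_{q,k}]$ for all large $k$. Take such a $k$ as in Lemma~\ref{lem:dense}. A homeomorphism of $U$ onto an open subset of $X$ restricts to a homeomorphism of an open neighbourhood of $x_{q,k}$ in $W[q,\tau_{q,k}]$ onto an open subset of $X$. By Corollary~\ref{cor:germ}, almost surely this happens for no pair $(q,k)$.
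\end{proof}

In Corollary~\ref{cor:independent}, and in the next proof, the space $X$ is a random compact subset of $\R^d$. The exceptional events assert the existence of a homeomorphism between compact neighbourhoods. Coding it by its graph shows that they are analytic, so we may condition on $X$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Fix rationals $0<q<q'<1$, let $q''$ be their midpoint, and put
\[
X_{q,q'}=W[0,q]\cup W[q',1].
\]
Given $W$ outside $(q,q')$, the increments of $W$ on $[q,q'']$ are those of the first half of a Brownian bridge. Their law is absolutely continuous with respect to Wiener measure. So Corollary~\ref{cor:germ} shows that, almost surely, the following holds for all $q,q',k$ with $\tau_{q,k}<q''$ and $\omega_{q,k}\in\cG$: no open neighbourhood of $x_{q,k}$ in $W[q,\tau_{q,k}]$ is homeomorphic to an open subset of $X_{q,q'}$.

Suppose that $h$ moves some point. Then there is a non-empty open set $U_0\subset U$ with $h(U_0)\cap U_0=\varnothing$. Choose $q<q'$ with $W[q,q']\subset U_0$. The set $h(U_0)$ is open in $T$ and avoids $W[q,q']$, so it is an open subset of $X_{q,q'}$. For a large $k$ as in Lemma~\ref{lem:dense}, the restriction of $h$ to a small open neighbourhood of $x_{q,k}$ contradicts the previous paragraph.
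\end{proof}

\section{What does the topology remember?}\label{sect:discussion}

Theorem~\ref{thm:rigid} says that every point of the trace is singled out by the topology alone. It is natural to ask how much of the geometry can be recovered in the same way. Conformal images of planar Brownian motion are again Brownian up to a time change, so the most one can hope for in the plane is the following.

\begin{question}
Does the homeomorphism type of the planar Brownian trace almost surely determine the trace locally up to conformal and anticonformal maps?
\end{question}

Our proof depends on the image of the homeomorphism being open. An arbitrary embedding may add connections that destroy barriers and bottlenecks, and the profile then gives no information.

\begin{question}
Does the Brownian trace in $\R^2$, or in $\R^3$, embed topologically into an independent copy?
\end{question}

Finally, Section~\ref{sect:profiles} is deterministic and may be of use for other random continua with local cut points. The surgery in Section~\ref{sect:cut}, on the other hand, relies on the Markov property. We do not know whether our results hold for fractional Brownian motion when it has double points but is not space-filling.

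\begin{thebibliography}{99}

\bibitem{BonkTran}
M.~Bonk and H.~Tran, \emph{The continuum self-similar tree}, Fractal Geometry and Stochastics VI, Birkh\"auser, 2021, 143--189.

\bibitem{Burdzy}
K.~Burdzy, \emph{Cut points on Brownian paths}, Ann. Probab. \textbf{17} (1989), 1012--1036.

\bibitem{BurdzyLawler}
K.~Burdzy and G.~F.~Lawler, \emph{Nonintersection exponents for Brownian paths. II. Estimates and applications to a random fractal}, Ann. Probab. \textbf{18} (1990), 981--1009.

\bibitem{CaiLiMesikepp}
G.~Cai, W.-B.~Li, and T.~Mesikepp, \emph{Quasisymmetric geometry of low-dimensional random spaces}, arXiv:2412.06366.

\bibitem{CroydonHambly}
D.~Croydon and B.~Hambly, \emph{Self-similarity and spectral asymptotics for the continuum random tree}, Stochastic Process. Appl. \textbf{118} (2008), 730--754.

\bibitem{DEK}
A.~Dvoretzky, P.~Erd\H{o}s, and S.~Kakutani, \emph{Double points of paths of Brownian motion in $n$-space}, Acta Sci. Math. (Szeged) \textbf{12} (1950), 75--81.

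\bibitem{Kesten}
H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. \textbf{4} (1963), 960--969.

\bibitem{Lawler}
G.~F.~Lawler, \emph{Hausdorff dimension of cut points for Brownian motion}, Electron. J. Probab. \textbf{1} (1996), no.~2.

\bibitem{LawlerWerner}
G.~F.~Lawler and W.~Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields \textbf{128} (2004), 565--588.

\bibitem{LeGallPaulin}
J.-F.~Le~Gall and F.~Paulin, \emph{Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere}, Geom. Funct. Anal. \textbf{18} (2008), 893--918.

\bibitem{Mandelbrot}
B.~B.~Mandelbrot, \emph{The Fractal Geometry of Nature}, Freeman, 1982.

\bibitem{MillerQian}
J.~Miller and W.~Qian, \emph{The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions}, Probab. Theory Related Fields \textbf{177} (2020), 677--709.

\bibitem{MillerTian}
J.~Miller and Y.~Tian, \emph{Quasisymmetric rigidity of the Brownian sphere}, arXiv:2606.10973.

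\bibitem{MortersPeres}
P.~M\"orters and Y.~Peres, \emph{Brownian Motion}, Cambridge University Press, 2010.

\bibitem{Troscheit}
S.~Troscheit, \emph{On quasisymmetric embeddings of the Brownian map and continuum trees}, Probab. Theory Related Fields \textbf{179} (2021), 1023--1046.

\bibitem{Whyburn}
G.~T.~Whyburn, \emph{Analytic Topology}, American Mathematical Society, 1942.

\bibitem{Yearwood}
S.~Yearwood, \emph{The topology of $\mathrm{SLE}_\kappa$ is random for $\kappa>4$}, Electron. J. Probab. \textbf{27} (2022).

\end{thebibliography}

\end{document}
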